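\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}

\newcommand{\CM}{\mathbb{C}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\PM}{\mathbb{P}}
\newcommand{\QM}{\mathbb{Q}}
\newcommand{\ZM}{\mathbb{Z}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\ic}{\mathbf{IC}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\title[On the growth of torsion]{On the growth of torsion in the intersection cohomology of Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
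We prove that every prime up to $(N!)^{1/2-o(1)}$ occurs as torsion in the local integral intersection cohomology of a Schubert variety for $GL_N$. We also determine the order of growth in the dimension: the least prime which occurs for no Schubert variety of type $A$ and dimension at most $d$ is $e^{\Theta(d)}$. The proof realises multiplication by a product of linear forms on $H^*((\PM^1)^r)$ inside an intersection form of a Bott-Samelson variety. The linear forms are chosen so that the relevant determinant is a norm from a multiquadratic field.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Schubert variety in the flag variety of $GL_N(\CM)$. The stalks of its rational intersection cohomology complex are given by Kazhdan-Lusztig polynomials. The integral complex $\ic(X,\ZM)$ is far less well understood, because its stalks and costalks may contain torsion. If one of them contains an element of prime order $p$, we say that $X$ \emph{has $p$-torsion} and that $p$ is a \emph{torsion prime} for $GL_N$. These are the primes for which the decomposition theorem fails for some Bott-Samelson resolution. By work of Soergel \cite{Soe} they also obstruct Lusztig's character formula.

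\begin{question}\label{q}
Which primes occur as torsion in a given rank? Which occur for Schubert varieties of a given dimension?
\end{question}

Earlier work has concentrated on the rank:
\begin{enumerate}
\item There are no torsion primes for $N \le 7$, and Braden found $2$-torsion for $N=8$ \cite{WB}. Polo found $p$-torsion for $N = 4p$ (see \cite[\S 1.5]{WICM}).
\item Williamson proved that the largest torsion prime grows at least exponentially in $N$. The first proof \cite{WT} uses Soergel bimodules and a formula of He and Williamson \cite{HW}, and the second \cite{W} is geometric. Both rely on the number theory in the appendix to \cite{WT} by Kontorovich, McNamara and Williamson.
\item Goertzen, Lacabanne, Tubbenhauer and Vaz \cite{GLTV} used webs to show that every prime $p$ is a torsion prime for some $N = O(\log p)$. They also show that almost all primes need $N \ge c\sqrt{\log p}$, for some $c>0$.
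\item Baine and Tubbenhauer \cite{BT} showed that, for fixed $p$ and growing $N$, almost every Schubert variety has $p$-torsion.
\end{enumerate}

We strengthen the main result of \cite{W} in both of the directions of Question \ref{q}.

\begin{thm}\label{thm:rank}
If $N$ is sufficiently large, then every prime
\[
p \le \Big( \frac{N}{\log^9 N} \Big)^{N/2} = (N!)^{1/2-o(1)}
\]
is a torsion prime for $GL_N$.
\end{thm}

\begin{thm}\label{thm:dim}
Consider Schubert varieties for general linear groups of all ranks.
\begin{enumerate}
\item For every $n \ge 1$ there is a Schubert variety of dimension $O(n)$ which has $p$-torsion for every prime $p < 2^n$.
\item The product of all primes which occur for Schubert varieties of dimension at most $d$ is at most $\exp(O(d \cdot 128^d))$.
\end{enumerate}
In particular, the least prime which does not occur in dimension at most $d$ is $e^{\Theta(d)}$.
\end{thm}

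We comment on these statements:
\begin{enumerate}
\item By the argument of \cite[\S 7]{WT}, Theorem \ref{thm:rank} shows that any bound on $p$ beyond which Lusztig's character formula holds for $SL_N$ is at least $(N!)^{1/2-o(1)}$.
\item Every Schubert variety of dimension $d$ already occurs for $GL_{2d}$, whereas the varieties resolved in \cite{W} have dimension of order $N^2$. Thus exponential growth in the dimension implies exponential growth in the rank. By Theorem \ref{thm:dim} the least dimension in which $p$ occurs is $O(\log p)$ for all primes, and has exact order $\log p$ for almost all primes.
\item We do not determine the order of growth in the rank, and we have no matching upper bound for the \emph{largest} torsion prime in either parameter. It is suggested in \cite{GLTV} that there may be torsion primes as large as $e^{cN^2}$. Our construction does not reach this.
\end{enumerate}

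\subsection{Main theorem}
The precise form of Theorem \ref{thm:rank} involves the ring
\[
A_r = \ZM[b_1, \dots, b_r]/(b_1^2, \dots, b_r^2) = H^*((\PM^1)^r;\ZM).
\]
A \emph{form} is the sum $\gamma$ of a non-empty set of variables, and $|\gamma|$ is its number of terms. A \emph{packet} of \emph{width} $m$ is a collection of forms, each with $m$ terms, whose supports lie in pairwise disjoint intervals of $\{1,\dots,r\}$. For example, any single form is a packet. An integer matrix \emph{drops rank at $p$} if its rank over $\FM_p$ is smaller than its rank over $\QM$. An element of a ring drops rank at $p$ if multiplication by it does.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item Let $\gamma_1, \dots, \gamma_M \in A_r$ be forms, divided into packets of widths $m_1, \dots, m_k$, and put
\begin{equation}\label{eq:N}
N = 2r + 2\sum_j |\gamma_j| + \sum_a m_a .
\end{equation}
If $\gamma_1 \cdots \gamma_M$ drops rank at a prime $p > \max m_a$, then $p$ is a torsion prime for $GL_N$.
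\item For every sufficiently large prime $p$ there are such forms and packets with
\[
N \le \frac{2 \log p}{\log\log p - 9 \log\log\log p}.
\]
\end{enumerate}
\end{thm}

Remarks:
\begin{enumerate}
\item If $M = r$ then the product is a multiple of $b_1 \cdots b_r$, and we obtain a $1 \times 1$ intersection form as in \cite{W}. The multiple is at most $\prod |\gamma_j| \le 2^N$. Hence (2) needs larger intersection forms. We use a block of size about $\log^4 N$ which is, up to an invertible rational matrix, multiplication by an algebraic integer lying in a prime ideal above $p$.
\item The coordinates of this algebraic integer are written in a base which is close to $N$ on a logarithmic scale. Each digit costs one term of one form, and hence two dimensions in \eqref{eq:N}. Everything else costs $o(N)$. This is the origin of the exponent $1/2$.
\end{enumerate}

\subsection{Sources of the ideas}
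The strategy of finding a smooth Bott-Samelson fibre and computing the Euler class of its normal bundle is taken from \cite{W}, and the sweeps of \S\ref{sec:chains} are modelled on the reduced expressions used there. Euler classes on products of projective spaces appear in Polo's example, and McNamara \cite{McN} obtains torsion from smooth fibres of more than half dimension. The orientation counts of \cite{GLTV}, including their binary chains, are close relatives of our $1\times 1$ forms. That paper also applies the duality of Achar and Riche \cite{AR}, as we do in Lemma \ref{lem:crit}. Our interleaving of rows and columns was suggested by the Bruhat hypercubes of \cite{ELPSW}. The expression of path counts as permanents goes back to Valiant \cite{V}. Bounding torsion primes by the size of a determinant follows Fiebig \cite{F}.

\section{Notation}

\emph{Varieties:} All varieties are complex and carry the metric topology. We write $G = GL_N(\CM)$ and identify $G/B$ with the variety of complete flags $E = (E_d)$ in $\CM^N$, where $\dim E_d = d$. An element $w \in S_N$ also denotes the corresponding coordinate flag. Its length is $\ell(w)$, its Schubert variety is $X_w = \overline{BwB/B}$, and its opposite cell is $U_w = B^-wB/B$. The longest element is $w_0$.

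\emph{Algebra:} The variables of $A_r$ have degree one, and $\int$ denotes the coefficient of the product of all the variables. Ranks cannot increase modulo $p$, so a direct sum of matrices drops rank at $p$ as soon as one summand does. Logarithms are natural and implied constants are absolute.

\section{What has to be shown}\label{sec:crit}

We recall some facts about parity sheaves from \cite[\S\S 2.5, 3.3, 4.1]{JMW} and \cite[\S 3]{WB}. For $\Bbbk = \QM$ or $\FM_p$, let $\EC^\Bbbk_w$ be the indecomposable parity sheaf supported on $X_w$, and let $\dim (\EC^\Bbbk_w)_z$ be the total dimension of its stalk at $z$. There is a unitriangular matrix of non-negative integers $(a_{x,w})_{x \le w}$ with
\begin{equation}\label{eq:a}
\dim (\EC^{\FM_p}_w)_z = \sum_x a_{x,w} \dim (\EC^{\QM}_x)_z \qquad \text{for all } z.
\end{equation}
The variety $X_w$ has $p$-torsion if and only if $a_{x,w} \ne 0$ for some $x < w$. If it has none, then $\ic(X_w,\FM_p)$ and $\ic(X_w,\QM)$ have stalks of the same graded dimensions.

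Given standard parabolic subgroups $P_1, \dots, P_l$, consider the generalised Bott-Samelson variety
\[
f : \widetilde X = P_1 \times_B \dots \times_B P_l/B \to G/B.
\]
The complex $Rf_*\Bbbk$ is a sum of shifts of parity sheaves. Let $\mu_x^\Bbbk$ be the total multiplicity of the shifts of $\EC_x^\Bbbk$. Then
\begin{equation}\label{eq:mult}
\mu_x^\QM = \sum_w a_{x,w}\, \mu_w^{\FM_p}.
\end{equation}
Because $f$ is $B$-equivariant, $f^{-1}(U_x)$ is smooth, and its normal bundle in $\widetilde X$ is trivial of rank $\ell(x)$. The inclusion of $F = f^{-1}(x)$ in $f^{-1}(U_x)$ defines an intersection form on $H_*(F;\Bbbk)$, whose rank is $\mu_x^\Bbbk$.

\begin{lem}\label{lem:crit}
Suppose that $F$, with its reduced structure, is smooth and connected and has torsion-free cohomology. If the Euler class $e \in H^*(F;\ZM)$ of its normal bundle in $f^{-1}(U_x)$ drops rank at $p$, then $X_{x^{-1}w_0}$ has $p$-torsion.
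\end{lem}

\begin{proof}
Under Poincar\'e duality the intersection form is $(\alpha,\beta) \mapsto \int_F \alpha\beta e$. Hence $\mu_x^{\FM_p} < \mu_x^\QM$, and by \eqref{eq:mult} there is $w > x$ with $a_{x,w} \ne 0$. (This already shows that $p$ is a torsion prime.)

Write $\hat z = z^{-1}w_0$. Achar and Riche \cite[\S 2.5]{AR} prove that in good characteristic, and so in every characteristic for $GL_N$, the composition multiplicities of costandard perverse sheaves are
\[
[\nabla_{\hat z} : \ic(X_{\hat w},\Bbbk)] = \dim (\EC^\Bbbk_w)_z .
\]
Over $\QM$ this is the Kazhdan-Lusztig inversion formula. Let $\chi^\Bbbk_w$ be the function on $S_N$ given by the Euler characteristics of the stalks of $\ic(X_{\hat w},\Bbbk)$. The corresponding function for $\nabla_{\hat z}$ does not depend on $\Bbbk$, so neither does $\sum_w \dim (\EC^\Bbbk_w)_z\, \chi^\Bbbk_w$. By \eqref{eq:a} and unitriangularity, $\chi_x^\QM = \sum_w a_{x,w} \chi_w^{\FM_p}$. The functions $\chi_w^{\FM_p}$ are linearly independent. Thus $\chi_x^\QM \ne \chi_x^{\FM_p}$, and $X_{\hat x}$ has $p$-torsion.
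\end{proof}

\section{Chains of flags}\label{sec:chains}

A \emph{step} is a subset $I \subset \{1, \dots, N-1\}$. A \emph{chain} for a sequence of steps $I_1, \dots, I_l$ is a sequence of flags $E^0, \dots, E^l$ with $E^j_d = E^{j-1}_d$ for all $d \notin I_j$. The chains starting at the standard flag form a generalised Bott-Samelson variety, and $f$ sends a chain to its last flag. This variety is a tower of flag bundles. In $K$-theory its tangent bundle is therefore the sum of one relative tangent bundle for each step. If $I_j = \{d\}$ this is the line bundle
\begin{equation}\label{eq:tangent}
\Hom(E^j_d/E^j_{d-1},\, E^j_{d+1}/E^j_d).
\end{equation}
We regard a reduced expression for $\sigma \in S_N$ as a sequence of one-element steps. The ends of a chain for it are in relative position at most $\sigma$. Two flags in relative position exactly $\sigma$ are joined by a unique chain.

Now let $\CM^N = \bigoplus_{u \in \Sigma} V_u$. A total order $\prec$ on $\Sigma$ and a collection $\varphi = (\varphi_u)$ of complete flags in the $V_u$ give a flag $E(\prec,\varphi)$ by concatenation. We call these flags \emph{adapted} to $\prec$. Given a second order $\prec'$, the relative position $\sigma$ of $E(\prec,\varphi)$ and $E(\prec',\varphi)$ does not depend on $\varphi$. A reduced expression for $\sigma$ is called a \emph{crossing} from $\prec$ to $\prec'$. Each flag in the chain joining these two flags is a shuffle of the $\varphi_u$.

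\begin{lem}\label{lem:cross}
Suppose that $\Sigma$ is cut into successive $\prec$-intervals $\Sigma_1, \Sigma_2, \dots$ and into successive $\prec'$-intervals $\Sigma'_1, \Sigma'_2, \dots$. Assume that the two orders agree on each of these intervals, and that $|\Sigma_a \cap \Sigma'_c| \le 1$ for all $a,c$. Let $W_a$ be the sum of the $V_u$ with $u \in \Sigma_1 \cup \dots \cup \Sigma_a$, and define $W'_c$ similarly.

Consider a chain for a crossing from $\prec$ to $\prec'$ whose first flag contains every $W_a$ and whose last flag contains every $W'_c$. Then it is the chain from $E(\prec,\varphi)$ to $E(\prec',\varphi)$ for some $\varphi$.
\end{lem}

\begin{proof}
The partial flags $W$ and $W'$ determine a double coset in $S_N$. Since the orders agree on each interval, $\sigma$ is its minimal element. The relative position of the ends of the chain lies in this double coset and is at most $\sigma$, so it equals $\sigma$. Hence the ends are of the required form with respect to some decomposition $\CM^N = \bigoplus \widetilde V_u$.

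Let $u \in \Sigma_a \cap \Sigma'_c$. Then
\[
\sum_{v \preceq u} \widetilde V_v = W_{a-1} + (W_a \cap W'_c) = \sum_{v \preceq u} V_v,
\]
and similarly for $\prec'$. Thus the ends are adapted for the original decomposition. At either end the subquotient belonging to $u$ is canonically identified with
\[
(W_a \cap W'_c)/(W_{a-1}\cap W'_c + W_a \cap W'_{c-1}),
\]
and both $V_u$ and $\widetilde V_u$ map isomorphically onto this space. Hence the two ends induce the same flag on $V_u$.
\end{proof}

Next consider a space $V_0 \oplus Z_1 \oplus \dots \oplus Z_k$ with $\dim V_0 = m \ge 1$ and $\dim Z_i = 2$. A \emph{sweep} is a sequence of steps made up of $k$ rounds. Round $i$ consists of
\begin{enumerate}
\item a crossing from the order $V_0, Z_{i-1}, \dots, Z_1, Z_i, Z_{i+1}, \dots, Z_k$ to the order $V_0, Z_i, Z_{i-1}, \dots, Z_1, Z_{i+1}, \dots, Z_k$;
\item optionally, the step $\{m\}$, which we call a \emph{touch} of $V_0$ and $Z_i$;
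\item optionally, the step $\{1, \dots, m-1\}$, which we call a \emph{reset} of $V_0$.
\end{enumerate}
Thus a sweep reverses the order of the $Z_i$.

\begin{lem}\label{lem:sweep}
Consider a chain for a sweep whose ends are adapted to the first and last order respectively. Then no touch changes the flag, and each crossing is the chain between two adapted flags with the same $\varphi$.
\end{lem}

\begin{proof}
Let $H_i$ be the member of dimension $m$ after round $i$. The first $i$ rounds do not change the member of dimension $m+2i$. Hence
\[
H_i \subset V_0 + Z_1 + \dots + Z_i.
\]
If $E$ and $E'$ are the flags before and after the crossing in some round, then $E_d \subset E'_{d+2}$ for all $d$. Indeed, this condition is closed, and it holds when the relative position is maximal. Touches and resets do not change members of dimension greater than $m$. Applying this to the rounds $i+1, \dots, k$, we see that $H_i$ lies in the member of dimension $m + 2(k-i)$ of the last flag:
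\[
H_i \subset V_0 + Z_k + \dots + Z_{i+1}.
\]
Hence $H_i = V_0$ for all $i$, and the touches do nothing. Modulo $V_0$ the crossings combine to a single crossing which reverses the $Z_i$. Now apply Lemma \ref{lem:cross}, with all intervals of size one.
\end{proof}

\section{Combinatorics of arrays}\label{sec:arrays}

We refer to the two coordinates of a point of $\ZM^2$ as its row and its column. An \emph{array} is a finite set $\Sigma \subset \ZM^2$ of \emph{sites}, each of which is a \emph{row head}, a \emph{column head} or a \emph{leaf}, such that:
\begin{enumerate}
\item a non-empty row consists either of a single column head, or of a row head followed (in order of increasing column) by leaves;
\item a non-empty column consists either of a single row head, or of a column head followed (in order of increasing row) by leaves.
\end{enumerate}
An array comes with the following additional data. Each site $u$ has a dimension $m_u \ge 1$, which is $2$ unless $u$ is a row head. Some of the leaves are \emph{active}, at least one in the row of each row head. The active leaves of each row are cut into intervals, called \emph{runs}.

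Put $V_u = \CM^{m_u}$ and $N = \sum m_u$. We use four orders on $\Sigma$:
\begin{itemize}
\item $\prec_1$ compares rows first and then columns;
\item $\prec_2$ compares columns first and then rows;
\item $\prec_0$ is obtained from $\prec_1$ by reversing the leaves within each row;
\item $\prec_3$ is obtained from $\prec_2$ by reversing the leaves within each column.
\end{itemize}
We identify $\bigoplus V_u$ with $\CM^N$ using $\prec_0$. A reset of a site is the step which changes only the flag inside the positions it currently occupies. Let $f : \widetilde X \to G/B$ be given by the following sequence of steps.
\begin{enumerate}
\item[(i)] Reset every site.
\item[(ii)] Pass from $\prec_0$ to $\prec_1$ by a sweep in each row which contains leaves. The head touches the active leaves, and is reset between consecutive runs.
\item[(iii)] Perform a crossing from $\prec_1$ to $\prec_2$.
\item[(iv)] Pass from $\prec_2$ to $\prec_3$ by a sweep in each column which contains leaves. The head touches the active leaves, and is never reset.
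\item[(v)] Reset every site.
\end{enumerate}
Let $x \in S_N$ be the coordinate flag which is adapted to $\prec_3$ and lists the standard basis of each $V_u$ in reverse order. It depends only on the sites, their kinds and their dimensions.

\begin{lem}\label{lem:length}
\begin{enumerate}
\item The total number of steps in all the crossings in (ii)--(iv) is $\ell(x) - \sum_u \binom{m_u}{2}$.
\item We have $\dim X_{x^{-1}w_0} \le \sum m_u m_v$, where the sum is over the pairs of distinct sites with $u \le v$ in both coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
Two sites in the same row can be exchanged only in (ii), two sites in the same column only in (iv), and any other pair only in (iii). So no pair is exchanged twice, which gives (1). The dimension in (2) is $\binom N2 - \ell(x)$, the sum of $m_um_v$ over the pairs with $u \prec_0 v$ and $u \prec_3 v$. For such a pair $u \le v$ in both coordinates.
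\end{proof}

\section{Geometry}\label{sec:geometry}

We keep the notation of the previous section and put $F = f^{-1}(x)$.

\begin{lem}\label{lem:fibre}
The fibre $F$ is a product of flag varieties. There is one factor $\PM^1$ for each leaf, one factor $\PM^1$ for each column head, and one copy of the flag variety of $V_u$ for each run in the row of a row head $u$.
\end{lem}

\begin{proof}
Take a chain in $F$. The steps (i) and (ii) do not change the partial flag given by the rows. The steps (iv) and (v) do not change the partial flag given by the columns. Lemma \ref{lem:cross} therefore applies to (iii), and shows that its ends are $E(\prec_1,\varphi)$ and $E(\prec_2,\varphi)$ for some $\varphi$.

The flag after (i) is adapted to $\prec_0$, and the flag before (v) is adapted to $\prec_3$. Hence Lemma \ref{lem:sweep} applies in the subquotient belonging to each row in (ii) and to each column in (iv). It follows that the chain is determined by the flags chosen at the resets in (i) and (ii). Conversely, any choice of these flags gives a point of $F$, since the resets in (v) lead from any flag adapted to $\prec_3$ to $x$. Both constructions are morphisms.
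\end{proof}

On each factor of $F$ consider the first Chern class of the tautological quotient line bundle. We call it $z_u$ for a leaf $u$, $b_c$ for a column head $c$, and $h_\rho$ for a run $\rho$. An active leaf $u$ belongs to a run $\rho(u)$, and its column has a head $c(u)$.

\begin{lem}\label{lem:euler}
The Euler class of the normal bundle of $F$ in $f^{-1}(U_x)$ is
\[
e = \prod_{u \text{ active}} (h_{\rho(u)} + z_u)(b_{c(u)} + z_u).
\]
\end{lem}

\begin{proof}
The class of the normal bundle in $K$-theory is $[T\widetilde X|_F] - [TF] - \ell(x)$. We go through the contributions of the steps to $[T\widetilde X|_F]$. The resets in (i) and (ii) contribute $[TF]$. The resets in (v) end at fixed flags in the $V_u$, and contribute a trivial class of rank $\sum \binom{m_u}{2}$. If two sites $u$ and $v$ are exchanged, then by \eqref{eq:tangent} the $m_um_v$ steps involved contribute the graded pieces of a filtration of the trivial bundle $\Hom(V_u,V_v)$ or of its dual. By Lemma \ref{lem:length}(1) these trivial contributions add up to $\ell(x)$.

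The class of the normal bundle is thus the sum of the line bundles \eqref{eq:tangent} of the touches. For a touch this is the bundle of maps from the quotient line of the head to the line in the leaf. Its first Chern class is $-(h_{\rho(u)}+z_u)$ in (ii) and $-(b_{c(u)}+z_u)$ in (iv). The Whitney formula gives the result.
\end{proof}

\section{Products of linear forms}\label{sec:forms}

\begin{lem}\label{lem:identify}
Let $A$ be a finite-dimensional commutative algebra over a field, let $b \in A$ satisfy $b^2=0$, and let $g \in A[z]$. Multiplication by $(b+z)g(z)$ on $A[z]/(z^2)$ has the same rank as multiplication by $g(b)$ on $A$.
\end{lem}

\begin{proof}
We have $(b+z)z = (b+z)b$. Hence the image of the first map is $(b+z)g(b)A$. Multiplication by $b+z$ is injective on $A$.
\end{proof}

Consider an array with $r$ column heads in which the number of leaves in each run $\rho$ equals the dimension $m_\rho$ of its row head. Each run defines a form $\gamma_\rho = \sum_{u \in \rho} b_{c(u)} \in A_r$.

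\begin{prop}\label{prop:forms}
Suppose that $\prod \gamma_\rho$ drops rank at $p$. Suppose also that either $p > m_\rho$ for all $\rho$, or the number of runs is $r$. Then $X_{x^{-1}w_0}$ has $p$-torsion.
\end{prop}

\begin{proof}
By Lemma \ref{lem:crit} we must show that $e$ drops rank at $p$. By the Leray-Hirsch theorem, $H^*(F;\ZM)$ is a free module over the ring
\[
A_r[h_\rho, z_u]/(h_\rho^{m_\rho}, z_u^2) \qquad (u \text{ active}),
\]
so we may work in this ring. Applying Lemma \ref{lem:identify} to each $z_u$, over $\QM$ and over $\FM_p$, we are reduced to the element
\[
e' = \prod_\rho \prod_{u \in \rho} (h_\rho + b_{c(u)}) \in A_r[h_\rho]/(h_\rho^{m_\rho}).
\]
If there are $r$ runs then $e'$ has top degree and equals $\prod \gamma_\rho h_\rho^{m_\rho-1}$, and we are done.

Otherwise we work over $\ZM_{(p)}$. Multiplication by $e'$ is a tensor product over $A_r$ of one operator for each run. The operator of a run with $m$ leaves is
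\[
h^i \mapsto \sum_{j = i+1}^{m} e_j h^{i+m-j} \qquad (0 \le i < m),
\]
where $e_j$ is the $j$-th elementary symmetric polynomial in the $b_{c(u)}$, $u \in \rho$. These variables square to zero, so $e_j = \gamma_\rho^j/j!$. Thus one entry of the matrix is $\gamma_\rho$, and it divides all the others. After row and column operations the $1 \times 1$ matrix $(\gamma_\rho)$ splits off as a direct summand. Hence multiplication by $\prod \gamma_\rho$ is a direct summand of multiplication by $e'$.
\end{proof}

\section{Counting paths}\label{sec:paths}

By a \emph{network} we mean a finite directed graph without directed cycles or multiple edges, together with a set $T$ of \emph{terminals}, which are vertices without outgoing edges. We take one square-zero variable $b_v$ for each vertex. For $v \notin T$ we put
\[
\gamma_v = b_v + \sum_{v \to v'} b_{v'}.
\]

\begin{lem}\label{lem:paths}
Let $I$ be a set of $|T|$ vertices. Then $\int \prod_{v \in I} b_v \prod_{v \notin T} \gamma_v$ is the number of families of $|T|$ vertex-disjoint paths from $I$ to $T$.
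\end{lem}

\begin{proof}
The coefficient counts the bijections from the complement of $T$ to the complement of $I$ which send each vertex to itself or to a successor. Iterating such a bijection from the vertices in $I$ gives disjoint paths ending in $T$. The other vertices are permuted, and hence are fixed because there are no cycles. Every family of paths arises exactly once.
\end{proof}

We allow edges to carry weights in $\ZM_{\ge 0}$, and count families of paths with the product of their weights. An edge whose weight is not specified has weight one. Weights can be removed without changing the count. An edge of weight $0$ is deleted. An edge $v \to v'$ of weight $m \ge 2$ is replaced by new vertices $v_0, \dots, v_{\lfloor \log_2 m \rfloor}$, an edge $v \to v_0$, two paths of lengths one and two from each $v_i$ to $v_{i+1}$, and an edge $v_i \to v'$ whenever the $i$-th binary digit of $m$ is $1$. This uses $O(\log m)$ new vertices and edges.

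The next lemma lets us realise arbitrary signed coefficients, at the price of an additive constant.

\begin{lem}\label{lem:junction}
Let $\SC$ be a finite set with $|\SC| \ge 2$, let $C \ge 1$ be an integer, and put $K = 4C^2|\SC|^4 - C$. Let
\[
\kappa : \SC \times \{0,1\} \times \SC \to \{-C, \dots, C\}
\]
be any function. There is a weighted acyclic graph with inputs $\SC \sqcup \{0,1\}$ and outputs $\SC \sqcup \{o\}$ in which the count of pairs of disjoint paths from inputs $\{a,i\}$ to outputs $\{a',o\}$ is $2(K + \kappa(a,i,a'))$, for all $a, a' \in \SC$ and $i \in \{0,1\}$. It has $O(|\SC|^2)$ vertices and edges, and its weights are at most $2C|\SC|^2$.
\end{lem}

\begin{proof}
For each triple $(a,i,a')$ take a middle vertex. Give it edges from the inputs $a$ and $i$, an edge to $o$, and an edge of weight $C - \kappa(a,i,a')$ to the output $a'$. The total weight of the paths from any input to any output is now at most $M = 2C|\SC|^2$. Add direct edges so that it is always exactly $M$.

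The pairs of paths from $\{a,i\}$ to $\{a',o\}$ then have total weight $2M^2$. Such a pair fails to be disjoint exactly when both paths use the middle vertex $(a,i,a')$. These pairs have total weight $2(C - \kappa(a,i,a'))$.
\end{proof}

We call this graph the \emph{junction} of $\kappa$.

\section{Norms from multiquadratic fields}\label{sec:norms}

For an integer $c \ge 1$ consider
\[
\Phi_c = (g_1 + 2g_2 + cg_3 + y_0)(g_1+g_2+g_3+y_1),
\]
where $g_1,g_2,g_3$ are square-zero variables and $y_0, y_1$ are parameters. Put
\[
Q_0 = \begin{pmatrix} c+2 & c \\ c & c+1 \end{pmatrix}, \qquad
Q_1 = \begin{pmatrix} 2c+4 & 2 \\ 2 & c+1 \end{pmatrix}.
\]

\begin{lem}\label{lem:cell}
Let $p \ge 5$. Up to row and column operations over $\ZM_{(p)}[y_0,y_1]$, the $8 \times 8$ matrix of multiplication by $\Phi_c$ has a direct summand $\Psi_c$ of size $6 \times 6$ with the following properties. Its upper left $2 \times 2$ block is $-6(y_0Q_0 + y_1Q_1)$, and all its other entries are homogeneous of degree at least two.
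\end{lem}

\begin{proof}
The pairing $\int vw$ in the variables $g_i$ is perfect. So we may replace our matrix by the Gram matrix of $\langle v,w \rangle = \int vw\Phi_c$. For homogeneous $v$ and $w$ this is homogeneous of degree $\deg v + \deg w - 1$ in $y_0,y_1$. Take the basis consisting of $1$, $g_3$, the elements
\[
k_1 = 3g_1 - (c+2)g_3, \qquad k_2 = 3g_2 - (c+1)g_3,
\]
and the four monomials of degree two or three. The part of $\Phi_c$ not involving $y_0,y_1$ is $3g_1g_2 + (c+1)g_1g_3 + (c+2)g_2g_3$. Hence
\[
\langle 1,1 \rangle = \langle g_3,g_3 \rangle = \langle 1, k_i \rangle = 0, \qquad \langle 1, g_3 \rangle = 3 .
\]
So the span of $1$ and $g_3$ splits off orthogonally. Let $\Psi_c$ be the Gram matrix of the projections of the other six basis vectors to its complement. The projections are homogeneous, which gives the claim about degrees. The projection of $k_i$ differs from $k_i$ by a multiple of $1$, so the upper left block is $(\langle k_i,k_j \rangle)$. It is read off from
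\begin{gather*}
k_1^2 = -6(c+2)g_1g_3, \qquad k_2^2 = -6(c+1)g_2g_3, \\
k_1k_2 = 9g_1g_2 - 3(c+1)g_1g_3 - 3(c+2)g_2g_3. \qedhere
\end{gather*}
\end{proof}

The matrix $\overline Q = Q_0+Q_1$ has determinant $(c+2)(5c+4) \ne 0$. The matrix $\adj(\overline Q)Q_0$ has trace $(c+2)(3c+5)$ and determinant $(c+2)(5c+4)(3c+2)$. Hence the integer matrix $\omega = 2\adj(\overline Q)Q_0 - (c+2)(3c+5)$ satisfies
\begin{gather}
\omega^2 = \Delta(c), \qquad \text{where } \Delta(c) = 3(c+1)(c+2)(3c^2-7c+6) > 0, \label{eq:Delta}\\
\overline Q\, \omega = (c+2)(7c+3)\,Q_0 - (c+2)(3c+5)\, Q_1. \label{eq:omega}
\end{gather}

Define $p_t$, $c_t$ and $\Delta_t$ for $t \ge 1$ recursively. Let $p_t$ be the least prime which is at least $5$ and does not divide $\Delta_1 \cdots \Delta_{t-1}$. Put $c_t = p_t - 1$ and $\Delta_t = \Delta(c_t)$. Since $3c_t^2 - 7c_t + 6 \equiv 16 \pmod{p_t}$, the prime $p_t$ divides $\Delta_t$ exactly once. It follows that the $p_t$ increase, and that no non-empty product of distinct $\Delta_t$ is a square. Every prime less than $p_t$ divides $6\Delta_1 \cdots \Delta_{t-1}$, which is at most $p_t^{O(t)}$. Chebyshev's estimate gives $p_t = O(t \log p_t)$, and so
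\begin{equation}\label{eq:ct}
c_t = O(t^2).
\end{equation}

Fix $s \ge 1$. We add a subscript $t$ to the matrices above when $c = c_t$, and we let $\omega_t$ act on the $t$-th factor of $(\ZM^2)^{\otimes s}$. For $\la \subset \{1,\dots,s\}$ put $\omega_\la = \prod_{t \in \la} \omega_t$. By the previous paragraph the $\omega_\la$ form a $\QM$-basis of a field, isomorphic to $\QM(\sqrt{\Delta_1}, \dots, \sqrt{\Delta_s})$.

\begin{lem}\label{lem:norm}
Let $p$ be a prime not dividing $2\Delta_1 \cdots \Delta_s$, and put
\[
L = 2^{s-1}, \qquad D = L\, \Delta_1 \cdots \Delta_s \lceil p^{1/L} \rceil .
\]
There is a set $\Lambda$ of $L$ subsets of $\{1, \dots, s\}$ with the following property. For every integer $Y > D$ there are integers $\xi_\la$ with $|\xi_\la| \le D$ such that the matrix
\[
\xi = Y + \sum_{\la \in \Lambda} \xi_\la \omega_\la
\]
has non-zero determinant divisible by $p$.
\end{lem}

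\begin{proof}
Subsets form a group under symmetric difference, and the Legendre symbol of $\prod_{t \in \la}\Delta_t$ modulo $p$ is a character of this group. Let $\Lambda$ be a subgroup of index two contained in its kernel. Then $\OC = \bigoplus_{\la \in \Lambda} \ZM\omega_\la$ is an order in a number field. Sending each $\omega_t$ to a square root of $\Delta_t$ in $\FM_{p^2}$ gives a ring homomorphism, which maps $\OC$ into $\FM_p$. Let $\mathfrak p \subset \OC$ be its kernel.

More than $p$ elements of $\OC$ have all their coordinates in $[0,p^{1/L}]$. Hence there is a non-zero $\eta \in \mathfrak p$ whose coordinates have absolute value at most $p^{1/L}$. Round the coordinates of $Y/\eta \in \OC \otimes \QM$ to the nearest integers to obtain $\theta \in \OC$, and put $\xi = \theta\eta \in \mathfrak p$. The coordinates of $\xi - Y = (\theta - Y/\eta)\eta$ have absolute value at most $D$. As $Y > D$, the element $\xi$ is non-zero, and so it is invertible over $\QM$. Finally, the Cayley-Hamilton theorem gives $\det \xi \in \xi\,\ZM[\xi] \subset \mathfrak p$. Hence $p$ divides $\det \xi$.
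\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Place a column head at $(-c,c)$ for $1 \le c \le r$, and a row head of dimension $m_a$ at $(a,-a)$ for $1 \le a \le k$. Place an active leaf at $(a,c)$ whenever $b_c$ occurs in a form of the $a$-th packet. By the definition of a packet, its forms cut the leaves of its row into runs. The total dimension is \eqref{eq:N}, and Proposition \ref{prop:forms} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
\emph{Step 1: parameters.} Let $p$ be large and put $\beta = \log p$. Let $s$ be the least odd integer with $2^{s-1} \ge \log^4\beta$, and put
\[
L = 2^{s-1} = k^2, \qquad q = \lfloor \beta/\log^8 \beta \rfloor .
\]
By \eqref{eq:ct} the prime $p$ exceeds every $\Delta_t$ with $t \le s$. Take $\Lambda$ and $D$ as in Lemma \ref{lem:norm}. By \eqref{eq:omega} there are integers $\sigma_t(\la,i)$ with
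\begin{equation}\label{eq:sigma}
\sigma_t(\la,0)\, Q_{t,0} + \sigma_t(\la,1)\, Q_{t,1} =
\begin{cases} \overline Q_t\,\omega_t & \text{if } t \in \la,\\ \overline Q_t & \text{if } t \notin \la. \end{cases}
\end{equation}
Their largest absolute value is $C = O(s^4)$. Put $\SC = (\Lambda \times \{\pm1\}) \sqcup \{*\}$, and define
\[
\kappa_t\big((\la,\e), i, (\la,\e')\big) = \e\e'\sigma_t(\la,i),
\]
with $\kappa_t = 0$ on all other triples. Let $K$ be as in Lemma \ref{lem:junction}. Apply Lemma \ref{lem:norm} with $Y = 3LD(K|\SC|)^s$ to obtain $\xi$. Define integers $\nu_a$ for $a \in \SC$ by
\[
\nu_{(\la,1)} = D + \xi_\la, \qquad \nu_{(\la,-1)} = D, \qquad \sum_{a \in \SC} \nu_a = 2^s \cdot 3LD .
\]
They are all non-negative. Put $n = \lfloor \log(2D)/\log q \rfloor + 1$ and write
\[
\nu_{(\la,1)} = \sum_{i=0}^{n-1} d_{\la,i}\, q^i \qquad \text{with } 0 \le d_{\la,i} < q .
\]

\emph{Step 2: the network.} Cut $\Lambda$ into sets $\Lambda_1, \dots, \Lambda_k$ of size $k$. Take copies $\SC_0, \dots, \SC_s$ of $\SC$, and vertices
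\[
\alpha_i, \quad \alpha_{i,j}, \quad \delta_{\la,d}, \quad \alpha' \qquad (0 \le i < n,\ 1 \le j \le k,\ \la \in \Lambda,\ 0 \le d < q).
\]
The first part of the network has the following edges, where elements of $\SC$ refer to $\SC_0$:
\begin{enumerate}
\item $\alpha_i \to \alpha_{i+1}$ of weight $q$, and $\alpha_i \to \alpha_{i,j}$;
\item the \emph{digit edges} $\alpha_{i,j} \to \delta_{\la, d_{\la,i}}$ for $\la \in \Lambda_j$;
\item $\delta_{\la,d} \to (\la,1)$ of weight $d$;
\item $\alpha_0 \to \alpha'$ of weight $D$, the edges $\alpha' \to (\la,-1)$, and $\alpha_0 \to *$ of weight $\nu_*$.
\end{enumerate}
The paths from $\alpha_0$ to $a \in \SC_0$ have total weight $\nu_a$.

For $1 \le t \le s$ attach the junction of $\kappa_t$. Its inputs are $\SC_{t-1}$ and two new vertices $\iota_{t,0}, \iota_{t,1}$. Its outputs are $\SC_t$ and a new vertex $o_t$. Finally, join $\SC_s$ to a new vertex $o_0$, by an edge of weight $1+\e$ from $(\la,\e)$ and an edge of weight $1$ from $*$. The terminals are $o_0, \dots, o_s$. Remove the weights as in \S\ref{sec:paths}, and call the resulting network $\Gamma$.

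For $\mathbf i \in \{0,1\}^s$ let $P_{\mathbf i}$ be the number of families of disjoint paths from the set $\{\alpha_0, \iota_{1,i_1}, \dots, \iota_{s,i_s}\}$ to the terminals. By induction on $t$, exactly two paths of such a family enter the $t$-th junction. One of them must end at $o_t$, and the other passes on to $\SC_t$. Hence $P_{\mathbf i}$ is obtained by applying the matrices $2(K + \kappa_t(-,i_t,-))$ in turn to the vector $\nu$, and then pairing with the weights of the final edges.

The $t$-th matrix multiplies the sum of all coordinates by $2K|\SC|$. It multiplies the difference of the coordinates $(\la,1)$ and $(\la,-1)$ by $4\sigma_t(\la,i_t)$. The final pairing adds the sum and all the differences. Therefore
\[
P_{\mathbf i} = 4^s \Big( Y + \sum_{\la \in \Lambda} \xi_\la \prod_{t=1}^s \sigma_t(\la,i_t) \Big),
\]
and \eqref{eq:sigma} gives
\begin{equation}\label{eq:block}
\sum_{\mathbf i} P_{\mathbf i}\; Q_{1,i_1} \otimes \dots \otimes Q_{s,i_s} = 4^s\, (\overline Q_1 \otimes \dots \otimes \overline Q_s)\, \xi .
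\end{equation}
The determinant of this matrix is non-zero and divisible by $p$.

\emph{Step 3: the forms.} Let $A_\Gamma$ be the ring generated by the square-zero variables of the vertices of $\Gamma$. Write $y_{t,i}$ for the variable of $\iota_{t,i}$, and put
\[
\Pi = b_{\alpha_0} \prod_{v \notin T} \gamma_v \in A_\Gamma .
\]
The degree of $\Pi$ is $s$ less than the top degree. By Lemma \ref{lem:paths} we have $\int \Pi \prod_t y_{t,i_t} = P_{\mathbf i}$.

For each $t$ adjoin three square-zero variables, and let $\Phi_{c_t}$ be the product of \S\ref{sec:norms} in these variables and $y_{t,0}, y_{t,1}$. Regard multiplication by $\Pi\, \Phi_{c_1} \cdots \Phi_{c_s}$ as a matrix over $A_\Gamma \otimes \ZM_{(p)}$. By Lemma \ref{lem:cell} it has the direct summand
\[
\Pi \cdot \Psi_{c_1} \otimes \dots \otimes \Psi_{c_s} .
\]
Entries of the tensor product of degree greater than $s$ are killed by $\Pi$. So the only non-zero entries come from the tensor product of the upper left blocks. They form the matrix \eqref{eq:block}, multiplied by $(-6)^s$ and by the top monomial of $A_\Gamma$. Hence this summand has the same rank as \eqref{eq:block}, both over $\QM$ and over $\FM_p$. We conclude that $\Pi\,\Phi_{c_1} \cdots \Phi_{c_s}$ drops rank at $p$.

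All the linear factors are forms, except for the factors $g_1 + 2g_2 + c_tg_3 + y_{t,0}$. In each of these, replace every repeated occurrence of a variable $g$ by a new square-zero variable $g'$, and add the factor $g+g'$ to the product. By Lemma \ref{lem:identify} this does not change the ranks. It adds $O(s^3)$ variables and terms in total. We now have a product of forms which drops rank at $p$.

\emph{Step 4: the packets and the rank.} Number the variables so that, for each $j$, those of the vertices $\alpha_{i,j}$ (for all $i$) and $\delta_{\la,d}$ (for all $\la \in \Lambda_j$ and all $d$) together form an interval. Then for each $i$ the forms of $\alpha_{i,1}, \dots, \alpha_{i,k}$ constitute a packet of width $k+1$. Make every other form a packet by itself.

We have $\log D = \beta/L + O(s\log s)$. So the number of digit edges is
\[
Ln = \frac{\beta}{\log q} + O(Ls\log s).
\]
The number of vertices of $\Gamma$, and the number of its remaining edges, are both
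\[
O\big( n \log q + nk + Lq\log q + \log D + s^2L^2 \big) = O(\beta/\log^3 \beta).
\]
The same bound therefore holds for the number of variables, for the number of terms which do not come from digit edges, and for the sum of the widths. Hence \eqref{eq:N} reads
\[
N = \frac{2\beta}{\log q} + O\Big( \frac{\beta}{\log^3\beta} \Big).
\]
Since $\log q = \log\beta - 8\log\log\beta + o(1)$, this is at most $2\beta/(\log\beta - 9\log\log\beta)$ for large $p$. All widths are at most $N < p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
A torsion prime for $GL_N$ remains one in every larger rank. Put $\psi(\beta) = \log\beta - 9\log\log\beta$. Both $\psi(\beta)$ and $2\beta/\psi(\beta)$ are increasing for large $\beta$. The hypothesis on $p$ says that $\log p \le \beta_0$, where $\beta_0 = N\psi(N)/2$. For large $N$ we have $\beta_0 \ge N$, and hence $2\beta_0/\psi(\beta_0) \le N$. So Theorem \ref{thm:main} covers all the primes in question above an absolute constant. Each of the finitely many smaller primes occurs in some fixed rank, by Polo's example or by Theorem \ref{thm:dim}(1).
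\end{proof}

\section{Growth in the dimension}\label{sec:dim}

\begin{proof}[Proof of Theorem \ref{thm:dim}(1)]
Let $p < 2^n$. Consider the network with vertices
\[
\alpha_i,\ \alpha'_i,\ \delta_i,\ \delta'_i,\ o_i \qquad (0 \le i < n),
\]
numbered $1, \dots, 5n$ by increasing $i$ and then in the order shown. Its edges are
\[
\alpha_i \to \alpha_{i+1}, \quad \alpha_i \to \alpha'_i, \quad \alpha'_i \to \alpha_{i+1}, \quad \alpha_i \to \delta_i, \quad o_i \to o_{i+1}
\]
whenever both ends exist, together with $\delta_i \to o_i$ if the $i$-th binary digit of $p$ is $1$ and $\delta_i \to \delta'_i$ otherwise. The only terminal is $o_{n-1}$. There are exactly $p$ paths from $\alpha_0$ to it.

Let $\gamma_0 = b_1$, and for $1 \le j < 5n$ let $\gamma_j$ be the form of the $j$-th vertex. By Lemma \ref{lem:paths} the product of these $5n$ forms is $p\, b_1 \cdots b_{5n}$, which drops rank at $p$. The number $|\gamma_j|$ is at most $4$ and does not depend on $p$. Moreover $\gamma_j$ involves only variables $b_c$ with $j \le c \le j+5$.

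We build an array as follows, for $0 \le j < 5n$ and $1 \le c \le 5n$. Place a row head of dimension $|\gamma_j|$ at $(-2j,2j-1)$, and a column head at $(-2c-1,2c)$. Place a leaf at $(-2j,2c)$ whenever $j \le c \le j+5$, and make it active if $b_c$ occurs in $\gamma_j$. The active leaves of each row form one run. By Proposition \ref{prop:forms} the variety $X_{x^{-1}w_0}$ has $p$-torsion.

Only the set of active leaves depends on $p$, so $x$ is the same for all $p < 2^n$. There are $O(n)$ sites, and the sum of the coordinates of each lies between $-1$ and $10$. So each site is comparable in both coordinates with a bounded number of others. Lemma \ref{lem:length}(2) gives $\dim X_{x^{-1}w_0} = O(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}(2)]
A reduced expression of length at most $d$ involves at most $2d$ coordinates. Hence each Schubert variety of dimension at most $d$ is isomorphic to some $X_w$ with $w \in S_{2d}$ and $\ell(w) \le d$. Counting Lehmer codes shows that there are at most $\binom{3d}{d} \le 8^d$ such $w$.

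Fix one of them, together with a reduced expression. Let $f$ be the corresponding Bott-Samelson resolution and $M$ the integral cohomology of its source. This is a module over $R = \ZM[\e_1, \dots, \e_{2d}]$, of rank at most $2^d$ over $\ZM$. It is obtained from the trivial module by applying the functors $R \otimes_{R^{s_i}} (-)$. If $m$ runs over a basis of $M'$, then the elements $1 \otimes m$ and $\e_i \otimes m - 1 \otimes \e_{i+1}m$ form a basis of $R \otimes_{R^{s_i}} M'$. In this basis $\e_i$ and $\e_{i+1}$ act by
\[
\begin{pmatrix} \e_{i+1} & 0 \\ 1 & \e_i \end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix} \e_i & 0 \\ -1 & \e_{i+1} \end{pmatrix},
\]
and the other variables act block diagonally. So $M$ has a basis in which every $\e_j$ has entries in $\{0,\pm1\}$.

Let $\Bbbk$ be $\QM$, or $\FM_p$ with $p > 2d$. Soergel \cite{Soe} proves that hypercohomology identifies the algebra of endomorphisms of all degrees of $Rf_*\Bbbk$ with $\End_R(M \otimes \Bbbk)$. The quotient of this algebra by its radical therefore has dimension $r_\Bbbk = \sum_x (\mu_x^\Bbbk)^2$. The form $(\phi,\phi') \mapsto \tr(\phi\phi')$ vanishes on the radical. Hence its rank is at most $r_\Bbbk$, with equality for $\Bbbk = \QM$.

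The space $\End_R(M \otimes \QM)$ is cut out by linear equations with bounded integer coefficients in at most $4^d$ unknowns. By Cramer's rule it has a basis of integer matrices $\phi_i$ with entries of size $\exp(O(d\,4^d))$. Choose a non-zero minor $\delta_w$ of size $r_\QM$ of the matrix $(\tr \phi_i\phi_j)$. Then $|\delta_w| \le \exp(O(d\,16^d))$.

Suppose that $X_w$ has $p$-torsion and $p > 2d$. Then $a_{x,w} \ne 0$ for some $x < w$. Since $\mu_w^{\FM_p} = 1$, equation \eqref{eq:mult} gives $r_{\FM_p} < r_\QM$. The $\phi_i$ reduce to elements of $\End_R(M \otimes \FM_p)$, so $p$ divides $\delta_w$. The product of all the primes which occur is thus at most
\[
(2d)!\, \prod_w |\delta_w| \le \exp(O(d \cdot 128^d)).
\]
The last assertion of the theorem follows from (1), (2) and Chebyshev's estimate.
\end{proof}

\end{document}
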